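# Simultaneous uniformization fails for typical polynomial foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ilyashenko asked whether the universal coverings of the leaves of a holomorphic foliation can be mapped onto domains in the Riemann sphere holomorphically in the initial condition. Glutsyuk found counterexamples on specially constructed surfaces, but the question remained open for generic foliations of $\mathbb C^2$ and $\mathbb{CP}^2$. We answer it negatively. In every degree $n\ge2$ there is a nonempty open set of foliations for which no cross-section, however small, admits a simultaneous uniformization. A random polynomial vector field of degree $n$ has this property with probability at least $1-e^{-cn^2}$. The obstruction comes from an explicit quadratic vector field and is stable under all holomorphic perturbations.

## 1. Introduction

Let $\mathcal F$ be a holomorphic foliation by curves of a complex manifold. Singular points are not included in the leaves. A *cross-section* is a connected complex hypersurface $B$, not necessarily closed, that avoids the singular set and is transverse to $\mathcal F$.

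The *covering manifold* $M_B$ is the set of leafwise paths starting on $B$, modulo leafwise homotopy with fixed ends [I1]. Its complex structure makes the endpoint map a local biholomorphism. The starting-point map $\pi:M_B\to B$ is holomorphic, and its fibres are the universal coverings of the leaves.

The cross-section $B$ is *uniformizable* if there is a holomorphic map $f:M_B\to\widehat{\mathbb C}$ that is injective on every fibre of $\pi$. Equivalently, $(\pi,f)$ identifies $M_B$ with a domain in $B\times\widehat{\mathbb C}$.

We call a regular point *obstructed* if no cross-section through it is uniformizable. This property depends only on the leaf (Lemma 1). We call $\mathcal F$ *nowhere uniformizable* if every leaf is obstructed.

### Previous results

In the late 1960s Ilyashenko asked whether transversal discs are always uniformizable. He later proved that a simultaneous uniformization with additional continuity and boundedness properties implies the persistence of complex limit cycles and the global extendability of Poincaré maps [I3]. The following was known.

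* The answer is positive for smooth families of compact curves (Bers [B]), near a nodal fibre (Ilyashenko [I2]), and for Stein families of complex lines (Nishino [Ni]).
* Glutsyuk found a non-uniformizable disc on a specially constructed algebraic surface [G1], and then a nowhere uniformizable foliation on another such surface [G2]. He asked whether even one non-uniformizable disc exists for a polynomial or holomorphic vector field on $\mathbb C^2$, or for a foliation of $\mathbb{CP}^2$ [G1, Question 1].
* Shcherbakov [S] constructed, for generic foliations, a uniformization that is finitely smooth in the initial condition. He records that the holomorphic conjecture is open for generic foliations of $\mathbb C^2$ and $\mathbb{CP}^2$.
* Deroin and Guillot [DG] proved that a foliation of projective space of degree at least two with nondegenerate singularities has no global foliated projective structure with injective developing maps. As they point out, such a structure is a stronger requirement than Ilyashenko's, so their theorem does not decide his question.

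### Results

Let $\mathcal A_n$ be the space of polynomial vector fields on $\mathbb C^2$ of degree at most $n$. Let $\mathcal B_n\supset\mathcal A_n$ be the space of fields
$$
(p_1-xp_0)\,\partial_x+(p_2-yp_0)\,\partial_y,\qquad \deg p_i\le n. \tag{1}
$$
This is $H^0(\mathbb{CP}^2,T\mathbb{CP}^2(n-1))$, and its elements with isolated zeros define the foliations of $\mathbb{CP}^2$ of degree $n$. For fields in $\mathcal A_n$ the line at infinity is invariant, so their other leaves are the same in $\mathbb C^2$ and in $\mathbb{CP}^2$.

**Theorem A.** *For every $n\ge2$ there is an open set $\mathcal U_n\subset\mathcal B_n$, with $\mathcal U_n\cap\mathcal A_n\neq\emptyset$, all of whose foliations are nowhere uniformizable. They have degree $n$ and only hyperbolic singular points.*

Thus the conjecture that a generic foliation of $\mathbb C^2$ or $\mathbb{CP}^2$ is simultaneously uniformizable is false in every degree $n\ge2$. It is false even for arbitrarily small cross-sections, and whether "generic" is meant in the sense of Baire, Lebesgue or Zariski. These foliations satisfy the hypotheses of [S], so the finite smoothness there cannot be improved to holomorphic dependence. The hypothesis of the persistence theorems of [I3] also fails throughout $\mathcal U_n$.

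In large degree, failure is the typical behaviour. A *Kostlan polynomial* of degree $n$ is
$$
\sum_{j+k\le n}\xi_{jk}\Big(\frac{n!}{j!\,k!\,(n-j-k)!}\Big)^{1/2}x^jy^k,
$$
where the $\xi_{jk}$ are independent standard complex Gaussians.

**Theorem B.** *There is $c>0$ with the following property. Let $n\geq2$, and let $p_0,p_1,p_2$ be independent Kostlan polynomials of degree $n$. Each of the following holds with probability at least $1-e^{-cn^2}$.*

1. *The foliation of $\mathbb C^2$ defined by $p_1\partial_x+p_2\partial_y$ is nowhere uniformizable.*
2. *The foliation of $\mathbb{CP}^2$ defined by (1) has an obstructed leaf.*

Both theorems come from one local obstruction. Put
$$
v_\delta=\big(2(x^2-1)-i\delta xy\big)\,\partial_x+(x^2+y^2-1)\,\partial_y .
$$
Let $v$ be a holomorphic vector field on a ball $\Omega$. We say that $\mathcal F$ *contains a copy of* $v$ if $\Omega$ embeds as an open subset of the ambient manifold so that $\mathcal F$ is regular and tangent to $v$ wherever $v\ne0$. We write $\|\cdot\|_\Omega$ for the supremum norm.

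**Theorem C.** *There are a ball $\Omega\subset\mathbb C^2$ centred at $0$ and numbers $\delta,\varepsilon>0$ with the following property. If a foliation of any complex surface contains a copy of a field $v$ with $\|v-v_\delta\|_\Omega<\varepsilon$, then it has an obstructed leaf. This leaf passes through a point $b(v)\in\Omega$ that depends continuously on $v$.*

**Theorem D.** *Let $m\ge2$.*

1. *For each $n\geq2$, the polynomial vector fields of degree $n$ on $\mathbb C^m$ that have an obstructed leaf contain a nonempty open set.*
2. *On any Stein manifold of dimension $m$, the holomorphic vector fields that have an obstructed leaf contain an open dense set.*

We do not prove that failure is dense in a fixed degree, and we do not decide the persistence conjecture itself.

### Method

The leaves of $v_0$ have cylindrical ends, on which $y\to\infty$ and $x\to t\in\mathbb C$. Averaging the Schwarzian derivative of a uniformization around these ends and taking a residue gives a holomorphic function $c(t)$. The invariant lines $x=\pm1$ force $c(\pm1)=0$. The line at infinity forces $|c(t)+t|<|t|$ on a large circle. These conditions contradict the maximum principle. The term containing $\delta$ then contracts the large disc to a point by holonomy.

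Testing a uniformization by its Schwarzian on parabolic leaves is an idea of Glutsyuk [G1]. So is localizing the failure by an attracting cycle and dense leaves [G2]. His obstruction uses infinitely many parabolic fibres and the identity theorem. Averaging lets us use just three, and this is what makes degree two possible.

## 2. Preliminaries

**Lemma 1.** *Let $B',B$ be cross-sections. Let $\alpha_b$, $b\in B'$, be a continuous family of leafwise paths from $b$ to a point of $B$. If $B$ is uniformizable, so is $B'$. Consequently the obstructed points form a union of leaves that is closed in the regular set.*

*Proof.* The map $M_{B'}\to M_B$ that sends a path $\gamma$ starting at $b$ to $\alpha_b^{-1}\gamma$ is holomorphic and bijective on fibres. Compose it with a uniformization of $B$.

It follows that every point whose leaf meets a uniformizable cross-section is unobstructed. The set of such points is open and is a union of leaves. ∎

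Write $\{g,z\}=g'''/g'-\frac32(g''/g')^2$ for the Schwarzian derivative. We use the chain rule
$$
\{g\circ s,z\}=\{g,s\}\,s'(z)^2+\{s,z\}
$$
and the Kraus–Nehari inequality [Ne]: if $g$ is meromorphic and injective on the disc $|z-z_0|<\rho$, then
$$
|\{g,z\}(z_0)|\le 6/\rho^2. \tag{2}
$$

## 3. The quadratic model

Consider
$$
v_0=2(x^2-1)\partial_x+(x^2+y^2-1)\partial_y .
$$
Its only zeros in $\mathbb C^2$ are $(\pm1,0)$. It is the Riccati form of the Legendre equation $((x^2-1)u')'+u/4=0$, though we will not use this.

With $\eta=1/y$, its leaves satisfy
$$
\frac{dx}{d\eta}=-\frac{2(x^2-1)}{1+\eta^2(x^2-1)} . \tag{3}
$$
This equation is regular at $\eta=0$. Let $X(t,\eta)$ be the solution with $X(t,0)=t$, so that
$$
X(t,\eta)=t-2(t^2-1)\eta+O(\eta^2). \tag{4}
$$

Near the line at infinity we use $z=1/x$ and $\sigma=x/(y-x)$. Direct computation gives $\dot z=-2(1-z^2)$ and $\dot\sigma=-(1+z^2\sigma(\sigma+2))/z$. Hence
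$$
\frac{dz}{d\sigma}=\frac{2z(1-z^2)}{1+z^2\sigma(\sigma+2)} . \tag{5}
$$
This equation has the entire solution $z\equiv0$. By continuous dependence and uniqueness, we can **fix $R\ge3$** so that, for $|t|=R$, the solution $z_t(\sigma)$ with $z_t(0)=1/t$ is holomorphic on $|\sigma|\le24$ and satisfies $0<|z_t|<1/50$ there.

Call $t$ *special* if $t=\pm1$ or $|t|=R$. To each special $t$ we attach a function $\sigma$, a radius $\rho_t$, and a map $\psi_t$ on the punctured disc $A_t=\{0<|\sigma|<\rho_t\}$.

* For $t=\pm1$, take $\sigma=1/y$, $\rho_t=\infty$ and $\psi_t(\sigma)=(t,1/\sigma)$.
* For $|t|=R$, take $\sigma=x/(y-x)$, $\rho_t=24$ and $\psi_t(\sigma)=z_t(\sigma)^{-1}\,(1,\,1+1/\sigma)$.

In both cases $\psi_t$ maps $A_t$ into a leaf of $v_0$ in $\mathbb C^2$. The function $\sigma$ is holomorphic near the image, and $\sigma\circ\psi_t=\mathrm{id}$.

Put $s_t(\eta)=\sigma(X(t,\eta),1/\eta)$. Then $s_{\pm1}(\eta)=\eta$. For $|t|=R$, formula (4) gives
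$$
s_t(\eta)=\frac{X\eta}{1-X\eta}=t\eta\Big(1+\Big(\frac2t-t\Big)\eta+O(\eta^2)\Big). \tag{6}
$$
For $t\ne0$, the change $(x,\eta)\mapsto(z,\sigma)$ is biholomorphic near $(t,0)$ and carries (3) to (5). Uniqueness of solutions therefore gives, for every special $t$ and small $\eta\neq0$,
$$
\psi_t(s_t(\eta))=(X(t,\eta),1/\eta). \tag{7}
$$

By compactness we can **fix $r>0$** with the following two properties.

* $X$ is holomorphic on $\{|t|<3R,\ |\eta|<2r\}$, and the denominator in (3) does not vanish along these solutions.
* For every special $t$, the map $s_t$ sends $\{|\eta|<2r\}$ injectively into $\{|\sigma|<\rho_t\}$, and (7) holds for $0<|\eta|<2r$.

Then $(t,\eta)\mapsto(X(t,\eta),1/\eta)$ identifies $\{|t|<3R,\ 0<|\eta|<2r\}$ with an open set $W\subset\mathbb C^2$. In these coordinates the foliation of $v_0$ is $t=\mathrm{const}$. Our cross-section is
$$
B=\{|t|<2R,\ \eta=r\},
$$
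which we identify with the disc $|t|<2R$.

Suppose that $v$ is close to $v_0$ on a large ball. Then $B$ is a cross-section for $v$. Following the leaves over $\eta=re^{i\theta}$, $0\le\theta\le2\pi$, defines a holomorphic return map $P_v$ near $\overline B$. It depends continuously on $v$, and $P_{v_0}=\mathrm{id}$.

**Lemma 2.** *For all small $\delta>0$ we have $P_{v_\delta}(\overline B)\subset B$.*

*Proof.* For $v_\delta$, the right side of (3) acquires the extra term
$$
\frac{i\delta x}{\eta\,(1+\eta^2(x^2-1))}.
$$
Along $\eta=re^{i\theta}$ the leaves therefore satisfy
$$
\frac{dt}{d\theta}=-\delta\, a(t,re^{i\theta}),\qquad
a(t,\eta)=\frac{X}{\partial_tX\cdot\big(1+\eta^2(X^2-1)\big)} .
$$
The function $a$ is holomorphic for $|\eta|<2r$, and $a(t,0)=t$. By the mean value property,
$$
P_{v_\delta}(t)=(1-2\pi\delta)\,t+O(\delta^2)
$$
uniformly on $\overline B$. ∎

## 4. The obstruction

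**Proposition 3.** *There are a ball $\Omega$ centred at $0$ and $\varepsilon_0>0$ with the following property. Suppose that $\|v-v_0\|_\Omega<\varepsilon_0$ and $P_v(\overline B)\subset B$. Then $B$ is not uniformizable for any foliation containing a copy of $v$.*

*Proof.* Suppose not. Then there are fields $v_k$, defined on balls exhausting $\mathbb C^2$, such that $v_k\to v_0$ locally uniformly and $P_{v_k}(\overline B)\subset B$. There are also foliations $\mathcal F_k$ containing copies of $v_k$, and uniformizations $f_k$ of their covering manifolds over $B$.

**Step 1: the Schwarzian on the cylindrical ends.** Put
$$
\eta=e^\zeta,\qquad H=\{\operatorname{Re}\zeta<\log2r\},\qquad \zeta_0=\log r .
$$
On compact subsets of $W$ the leaves of $v_k$ satisfy $dt/d\eta=G_k(t,\eta)$, where $G_k\to0$. Let $T_k(t,\zeta)$ solve
$$
\partial_\zeta T_k=e^\zeta G_k(T_k,e^\zeta),\qquad T_k(t,\zeta_0)=t. \tag{8}
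$$

Let $K\subset H$ be a closed rectangle with sides parallel to the axes and with $\zeta_0$ in its interior. For large $k$, the function $T_k$ is defined near $\overline B\times K$. The solution over the segment $[\zeta_0,\zeta]$ is a leafwise path starting at $t\in B$, so it defines a point of the covering manifold of $\mathcal F_k$. Let $g_k(t,\zeta)\in\widehat{\mathbb C}$ be the value of $f_k$ at that point. It depends holomorphically on $(t,\zeta)$.

*We claim that, for large $k$, the map $g_k(t,\cdot)$ is injective on $K$ for every $t\in B$.* Take $k$ so large that $T_k$ is also defined on the rectangle with the same centre and width as $K$ and three times its height.

Suppose that $g_k(t,\zeta)=g_k(t,\zeta')$ for distinct $\zeta,\zeta'\in K$. Since $f_k$ is injective on fibres, the two points of the universal covering coincide. After interchanging $\zeta$ and $\zeta'$ if necessary, we have $\zeta'=\zeta+2\pi ij$ with $j\ge1$, and the solution over $[\zeta,\zeta']$ is a null-homotopic loop in its leaf. Such a loop has trivial holonomy, so
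$$
T_k(t',\zeta+2\pi ij)=T_k(t',\zeta)\qquad\text{for all $t'$ near $t$.}
$$
Equation (8) is $2\pi i$-periodic, so by uniqueness the same equality holds with $\zeta_0$ in place of $\zeta$. This says that $P_{v_k}^j(t')=t'$ near $t$, and hence on all of $B$. That is impossible, because $P_{v_k}^j(B)$ is relatively compact in $B$. The claim is proved.

Let $q_k(t,\zeta)$ be the Schwarzian of $g_k(t,\cdot)$ with respect to the local coordinate $\eta=e^\zeta$. The chain rule gives $\{g_k,\zeta\}=\eta^2q_k-\frac12$. By the claim, inequality (2) and Montel's theorem, a subsequence of $(q_k)$ converges to a holomorphic function $q$ on $B\times H$ satisfying

> **(i)** $\displaystyle\ \Big|e^{2\zeta}q(t,\zeta)-\frac12\Big|\le\frac6{(\log2r-\operatorname{Re}\zeta)^2}.$

**Step 2: continuation along the special leaves.** For special $t$, define a germ $\tilde q_t$ at $\sigma=s_t(r)$ by
$$
q(t,\log\eta)=\tilde q_t(s_t(\eta))\,s_t'(\eta)^2+\{s_t,\eta\}, \tag{9}
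$$
where $\eta$ is near $r$ and $\log\eta$ is near $\zeta_0$. We show that

> **(ii)** for every special $t$, the germ $\tilde q_t$ continues analytically along every path in $A_t$, and all its branches satisfy
> $$|\tilde q_t(\sigma)|\le\frac{6}{\min(|\sigma|,\ \rho_t-|\sigma|)^2}.$$

Fix a special $t$, and parametrize the leaf of $v_k$ through $t\in B$ by the function $\sigma$. The universal covering of $A_t$ is a half-plane or a plane in the coordinate $\log\sigma$. By (7) and continuous dependence, these parametrizations are defined on any compact convex subset of it for large $k$, and they converge to $\psi_t$.

Lift them to the covering manifolds and compose with $f_k$, obtaining functions $\tilde g_k$. Each $\tilde g_k$ is injective on every disc in its domain that projects injectively to $A_t$, since $\sigma$ separates the corresponding points of the leaf. By (2), a subsequence of $\{\tilde g_k,\sigma\}$ converges on the universal covering of $A_t$ to a function satisfying the bound in (ii).

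Near $\eta=r$ we have $g_k(t,\log\eta)=\tilde g_k(s_{t,k}(\eta))$, where $s_{t,k}$ expresses $\sigma$ in terms of $\eta$ along the leaf of $v_k$. Since $s_{t,k}\to s_t$, the chain rule shows that the limit has germ $\tilde q_t$. This proves (ii).

**Step 3: averaging.** Let $\mathcal Q$ be the set of all holomorphic functions on $B\times H$ that satisfy (i) and (ii). We have shown that it is nonempty.

The set $\mathcal Q$ is convex, because $q\mapsto\tilde q_t$ is affine. It is compact for locally uniform convergence, by Montel's theorem on $B\times H$ and on the universal covering of each $A_t$. It is also invariant under the shift $\zeta\mapsto\zeta+2\pi i$. Indeed, the shift preserves (i), and it replaces $\tilde q_t$ by its continuation along the loop $s_t(re^{i\theta})$.

Take $q\in\mathcal Q$ and form the averages
$$
\frac1N\sum_{j=0}^{N-1}q(t,\zeta+2\pi ij)\in\mathcal Q .
$$
By (i), the shift changes such an average by $O(1/N)$, locally uniformly. A limit point is therefore a shift-invariant element of $\mathcal Q$. We regard it as a holomorphic function $q(t,\eta)$ on $B\times\{0<|\eta|<2r\}$.

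By (i), $\eta^2q\to\frac12$ as $\eta\to0$. Hence
$$
q(t,\eta)=\frac1{2\eta^2}+\frac{c(t)}\eta+O(1), \tag{10}
$$
where the residue $c(t)$ is holomorphic on $B$.

**Step 4: the residues are incompatible.** Let $t$ be special. The loop $s_t(re^{i\theta})$ generates $\pi_1(A_t)$, so $\tilde q_t$ is now single-valued on $A_t$. By (9) and (10),
$$
\tilde q_t(\sigma)=\frac1{2\sigma^2}+\frac{\beta_t}\sigma+O(1).
$$
Integrating over $|\sigma|=\rho$ and using (ii) gives $|\beta_t|\le6/\rho$ for every finite $\rho\le\rho_t/2$.

For $t=\pm1$ we have $\rho_t=\infty$ and $s_t(\eta)=\eta$. Thus
$$
c(1)=c(-1)=0. \tag{11}
$$

For $|t|=R$ we get $|\beta_t|\le\frac12$. By (6),
$$
\frac{s_t'}{s_t}=\frac1\eta+\frac2t-t+O(\eta).
$$
Substituting into (9) gives
$$
q=\Big(\frac12+\beta_t\,t\eta+O(\eta^2)\Big)\Big(\frac1\eta+\frac2t-t+O(\eta)\Big)^2+O(1).
$$
Therefore $c(t)=2/t-t+\beta_tt$, and
$$
|c(t)+t|\le\frac2R+\frac R2<R\qquad(|t|=R). \tag{12}
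$$

The function
$$
1+\frac{c(t)-c(-t)}{2t}
$$
is holomorphic on $B$. By (12) its modulus is less than $1$ on $|t|=R$. By (11) it equals $1$ at $t=1$. This contradicts the maximum principle. ∎

**Proof of Theorem C.** Take $\Omega$ and $\varepsilon_0$ from Proposition 3. By Lemma 2, choose $\delta>0$ with $\|v_\delta-v_0\|_\Omega<\varepsilon_0$ and $P_{v_\delta}(\overline B)\subset B$. Both conditions persist when $\|v-v_\delta\|_\Omega<\varepsilon$, for some $\varepsilon>0$.

For such $v$, the Schwarz lemma shows that $P_v$ has a unique fixed point $b(v)\in B$, which is attracting, and that $P_v^j\to b(v)$ uniformly on $B$. The point $b(v)$ depends continuously on $v$.

If $b(v)$ were unobstructed, Lemma 1 would give a uniformizable disc $B_0\subset B$ around it. For large $j$ the holonomy map $P_v^j$ sends $B$ into $B_0$. By Lemma 1 again, $B$ would be uniformizable, contradicting Proposition 3. ∎

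**Remark.** The field $v_0$ itself answers Glutsyuk's question. Take $\mathcal F_k$ to be its foliation of $\mathbb C^2$ for all $k$. The contraction was used only to show that the loops in Step 1 are not null-homotopic. For $v_0$ this follows from the form $y\,dy/(x^2+y^2-1)$. It is $y$ times the time form, so it is holomorphic on the leaves, and its period around the end is $-2\pi i$. Thus $B$ is not uniformizable for $v_0$.

## 5. Open sets of nowhere uniformizable foliations

We use the classical genericity theorems of Khudai-Verenov and Ilyashenko; see [KV], [IY, Chapter V] and the summary in [GK, §§1–2]. For $n\ge2$, Lebesgue almost every $v\in\mathcal A_n$ has the following properties.

* **(G1)** It defines a foliation of $\mathbb{CP}^2$ of degree $n$ with only hyperbolic singular points. The line at infinity, with the singular points removed, is a leaf $L_\infty$.
* **(G2)** The holonomy group $G$ of $L_\infty$ is noncommutative, and its multipliers are dense in $\mathbb C^*$.
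* **(G3)** Every other leaf is dense in $\mathbb{CP}^2$.

We need density to survive perturbation in $\mathcal B_n$. Stability of this kind is due to Loray and Rebelo [LR]. We prove the version we need, using Ilyashenko's approximation of linear maps by holonomy maps.

**Lemma 4.** *Suppose that $v_*\in\mathcal A_n$ satisfies (G1)–(G3). There are a transversal disc $D$ and a neighbourhood of $v_*$ in $\mathcal B_n$ such that, for every $v$ in this neighbourhood, every leaf that meets $D$ is dense in $\mathbb{CP}^2$.*

*Proof.* Choose a transversal to $L_\infty$ with a coordinate $z$ in which some $g\in G$ is $g(z)=\mu z$, $|\mu|<1$. Rescale $z$ so that $g$ is a holonomy map on a neighbourhood of $|z|\le3$.

For $\gamma\in G$ we have $g^{-j}\gamma g^j(z)\to\gamma'(0)z$. Hence, by (G2), every map $z\mapsto\nu z$ with $\nu\neq0$ is a uniform limit of holonomy maps of $v_*$ on any compact set $K$ with $K\cup\nu K\subset\{|z|<3\}$.

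Since $G$ is noncommutative, it contains a nonlinear germ $\gamma$. The function $z\gamma'(z)/\gamma(z)$ is nonconstant and equals $1$ at $0$. So it has modulus less than $1$ at some small $z_0\ne0$. The map $h=z_0\gamma/\gamma(z_0)$ then has an attracting fixed point at $z_0$.

Pass to the coordinate $u=\log(z/z_0)$. Then $h(0)=0$, and $|h'|\le\theta<1$ on a small closed disc $D'=\{|u|\le r_1\}$. Put $D=\{|u|<r_0\}$, where $0<r_0<(1-\theta)r_1$.

The maps $h+a$ with $|a|\le r_0$ send $D'$ into its interior, and the open sets $h(D)+a$ cover $\overline D$. These maps are limits of holonomy maps near $D'$. Taking a finite subcover and approximating, we obtain holonomy maps $h_1,\dots,h_l$ such that
$$
h_i(D')\subset\operatorname{int}D',\qquad \max_{D'}|h_i'|<1,\qquad \overline D\subset\bigcup_i h_i(D). \tag{13}
$$
These conditions persist for the corresponding holonomy maps of every $v$ near $v_*$.

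By (13), each point of $D$ lies in sets $h_{i_1}\circ\dots\circ h_{i_j}(D)$ with $j$ arbitrarily large, and the diameters of these sets tend to zero. So a leaf that meets $D$ is dense in $D$. Its closure then contains every leaf that meets $D$. A single leaf has empty interior, so it remains to show that all leaves but at most one meet $D$.

Remove from $\mathbb{CP}^2$ small disjoint open balls around the singular points of $v_*$, each relatively compact in an affine chart. Call the remaining compact set $Y$. Every leaf of $v$ meets $Y$. Otherwise it would be a bounded trajectory of a polynomial vector field, hence complete, and hence constant by Liouville's theorem.

By (G3) and compactness, the following hold for $v_*$ and for all nearby $v$:

* every leaf that meets $Y$ meets the transversal disc $\{|z|<1\}$;
* every leaf that meets the annulus $\{|\mu|\le|z|\le2\}$ meets $D$.

Finally, the perturbation of $g^{-1}$ is uniformly expanding on $\{|z|\le|\mu|\}$ and maps this disc into $\{|z|\le2\}$. At most one point stays in the smaller disc under all iterates, and every other point reaches the annulus. ∎

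**Proof of Theorem A.** The fields with $\|v-v_\delta\|_\Omega<\varepsilon$ form a nonempty open subset of $\mathcal A_n$. Choose $v_*$ in it satisfying (G1)–(G3), and apply Lemma 4.

The leaf of $v_*$ through $b(v_*)\in\mathbb C^2$ is dense, so it meets $D$. By continuity, the leaf of $v$ through $b(v)$ meets $D$ for all $v$ in a small neighbourhood $\mathcal U_n$ of $v_*$ in $\mathcal B_n$. This leaf is dense by Lemma 4 and obstructed by Theorem C. By Lemma 1, every leaf is obstructed.

After shrinking $\mathcal U_n$, the singular points remain isolated and hyperbolic. ∎

## 6. Random foliations

We show that a random field contains a copy of a field close to $v_\delta$ at scale $n^{-1/2}$. The argument follows the barrier and concentration method of Nazarov and Sodin [NS], with peak sections as in Gayet and Welschinger [GW].

Fix $\Omega,\delta,\varepsilon$ from Theorem C. Write $\|\cdot\|_2$ for the $L^2$ norm on the doubled ball $2\Omega$. A standard Gaussian vector in a Hermitian space has density proportional to $e^{-\|h\|^2}$.

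**Lemma 5.** *Let $\xi$ be a standard Gaussian vector in a finite-dimensional Hermitian space $E$. Let $L_1,\dots,L_N$ be linear maps from $E$ to the holomorphic vector fields on $2\Omega$. Suppose that, for some constant $C$:*

* *(a) $\sum_j\|L_jh\|_2^2\le C\|h\|^2$ for all $h\in E$;*
* *(b) $\mathbf E\|L_j\xi\|_2^2\le C$ for all $j$;*
* *(c) for each $j$ there is $h_j\in E$ with $\|h_j\|^2\le C$ and $\|L_jh_j-v_\delta\|_\Omega<\varepsilon/4$.*

*Then*
$$
\mathbf P\big(\|L_j\xi-v_\delta\|_\Omega\ge\varepsilon\text{ for all }j\big)\le e^{-c_1N},
$$
*where $c_1>0$ depends only on $C,\Omega,\varepsilon$.*

*Proof.* By (b), $\|L_j\xi\|_2^2\le2C$ with probability at least $1/2$. By Montel's theorem, the holomorphic fields with this bound are covered by a finite number $M$ of open balls of radius $\varepsilon/8$ in the norm $\|\cdot\|_\Omega$. One of these balls contains $L_j\xi$ with probability at least $1/(2M)$.

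If $\xi'$ is an independent copy of $\xi$, then $(\xi-\xi')/\sqrt2$ has the law of $\xi$. Hence the symmetric set $S_j=\{h:\|L_jh\|_\Omega<\varepsilon/4\}$ has probability at least $1/(4M^2)$. By symmetry,
$$
\mathbf P(\xi\in S_j+h_j)=e^{-\|h_j\|^2}\,\mathbf E\big[\mathbf 1_{S_j}(\xi)\cosh(2\operatorname{Re}\langle\xi,h_j\rangle)\big]\ge p:=\frac{e^{-C}}{4M^2}.
$$
So $\|L_j\xi-v_\delta\|_\Omega<\varepsilon/2$ with probability at least $p$.

Put
$$
\Phi(h)=\sum_j\max\big(0,\ \varepsilon-\|L_jh-v_\delta\|_\Omega\big).
$$
Then $\mathbf E\,\Phi(\xi)\ge Np\varepsilon/2$. For holomorphic fields, $\|\cdot\|_\Omega$ is bounded by a constant times $\|\cdot\|_2$. So (a) and the Cauchy–Schwarz inequality show that $\Phi$ is Lipschitz with a constant $\Lambda\le C'\sqrt N$.

The Gaussian concentration inequality [Le] states that
$$
\mathbf P(\Phi\le\mathbf E\Phi-s)\le e^{-s^2/(2\Lambda^2)}.
$$
Taking $s=\mathbf E\Phi$ gives $\mathbf P(\Phi=0)\le e^{-c_1N}$. ∎

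**Proof of Theorem B.** Write $z=(x,y)$. In this proof $C$ denotes constants independent of $n$. A Kostlan polynomial is a standard Gaussian vector for the norm
$$
\|p\|^2=\binom{n+2}2\int_{\mathbb C^2}\frac{|p(z)|^2}{(1+|z|^2)^n}\,d\mu(z),\qquad
d\mu=\frac{2\,dV}{\pi^2(1+|z|^2)^3}. \tag{14}
$$
Let $E$ be the space of pairs $(p_1,p_2)$ in case 1, and of triples $(p_0,p_1,p_2)$ in case 2. For $h\in E$, let $V_h$ be the field (1), with $p_0=0$ in case 1.

For $|a|\le1$ put
$$
k_a(z)=\frac{(1+\langle z,a\rangle)^n}{(1+|a|^2)^{n/2}},\qquad
d_a(z)=1-\frac{|1+\langle z,a\rangle|^2}{(1+|z|^2)(1+|a|^2)} .
$$
Then
$$
|k_a|^2=(1+|z|^2)^n(1-d_a)^n,\qquad
\frac{|z-a|^2}{2(1+|z|^2)}\le d_a(z)\le|z-a|^2. \tag{15}
$$

For large $n$, choose $N\ge n^2/C$ points $a_j$ in the unit ball so that the balls $\Omega_j=a_j+2\Omega/\sqrt n$ are disjoint. Define
$$
L_jh(w)=\frac{V_h(z)}{k_{a_j}(z)},\qquad z=a_j+\frac w{\sqrt n},\quad w\in2\Omega .
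$$
The foliation of $V_h$ contains a copy of $L_jh$. We check the hypotheses of Lemma 5.

On $\Omega_j$ the variable $z$ is bounded, and $|k_{a_j}|^2\ge(1+|z|^2)^n/C$ by (15). Changing variables gives
$$
\|L_jh\|_2^2\le Cn^2\sum_i\int_{\Omega_j}\frac{|p_i|^2}{(1+|z|^2)^n}\,d\mu .
$$
Summing over $j$ and using (14) gives (a). Since $\mathbf E|p_i(z)|^2=(1+|z|^2)^n$ and $\mu(\Omega_j)\le Cn^{-2}$, the same inequality gives (b).

For (c), write $a=a_j$, take $p_0=0$, and let $h_j$ be the polynomial field
$$
h_j(z)=k_a(z)\Big(\frac{1+|a|^2}{1+\langle z,a\rangle}\Big)^2\,v_\delta\big(\sqrt n\,(z-a)\big).
$$
It has degree at most $n$, and $L_jh_j=(1+O(n^{-1/2}))\,v_\delta$ uniformly on $\Omega$. By (15),
$$
\frac{|h_j(z)|^2}{(1+|z|^2)^n}\le C(1-d_a)^{n-2}(1+nd_a)^2 .
$$
By unitary invariance of the Fubini–Study measure $\mu$, the function $d_a$ has distribution $2s\,ds$ on $[0,1]$. Hence
$$
\|h_j\|^2\le Cn^2\int_0^1(1-s)^{n-2}(1+ns)^2s\,ds\le C .
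$$
This proves (c) for large $n$.

By Lemma 5 and Theorem C, there is an obstructed leaf with probability at least $1-e^{-cn^2}$ for all large $n$. For each of the finitely many remaining $n\ge2$, this probability is positive by Theorem A. Decreasing $c$ covers those degrees too.

In case 1 the obstructed leaf lies in $\mathbb C^2$. The Gaussian law is absolutely continuous on $\mathcal A_n$, so this leaf is almost surely dense by (G3). By Lemma 1 the foliation is then nowhere uniformizable. ∎

## 7. Higher dimensions

Theorem C holds in every dimension $m\ge2$. Add coordinates $w\in\mathbb C^{m-2}$, extend $v_0$ by $\dot w=0$, and put
$$
v_\delta=v_0-i\delta y\Big(x\,\partial_x+\sum_jw_j\,\partial_{w_j}\Big).
$$
Replace $B$ by its product with the unit polydisc in $w$. The proof changes in three places.

* The computation of Lemma 2 applies to each $w_j$ as well, and gives $P_{v_\delta}=(1-2\pi\delta)\,\mathrm{id}+O(\delta^2)$.
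* Step 1 of Proposition 3 is carried out with $(t,w)$ in place of $t$. Steps 2–4 are then applied to the restriction of $q$ to $w=0$.
* The Earle–Hamilton theorem [EH] replaces the Schwarz lemma. A holomorphic self-map of a polydisc with relatively compact image has a unique fixed point, which is attracting, and its iterates converge uniformly to that point.

**Proof of Theorem D.** Part 1 follows because $v_\delta$ is quadratic.

For part 2, let $V$ be a holomorphic vector field on a Stein manifold $Z$, and let $K\subset Z$ be compact and holomorphically convex. Choose $p\notin K$, an open neighbourhood $U_1$ of $K$, and a coordinate neighbourhood $U_2$ centred at $p$ and disjoint from $U_1$.

The set $K\cup\{p\}$ is holomorphically convex, so it has a holomorphically convex compact neighbourhood $K'\subset U_1\cup U_2$. Rescale the coordinates on $U_2$ so that $\overline\Omega\subset K'$.

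By the Oka–Weil theorem for sections of $TZ$, there is a global holomorphic field that is arbitrarily close to $V$ on $K$ and to $v_\delta$ on $\Omega$. By Theorem C, this field and all nearby fields have an obstructed leaf. Since $V$ and $K$ were arbitrary, the fields with an obstructed leaf contain an open dense set. ∎
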